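\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{framed}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\VC}{\mathrm{VC}}
\newcommand{\qn}[1]{\| #1 \|_Q}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}

\title{Private Synthetic Data Is Computationally\\ Equivalent to Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

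\begin{document}
\maketitle

\begin{abstract}
We characterize the families of counting queries for which differentially private synthetic data can be generated efficiently, when there is time to list the data universe $X$ but not the query family $Q$. They are exactly the families that can be agnostically learned, efficiently and without privacy. The equivalence holds for every $Q$, for arbitrary algorithms, and for both pure and approximate differential privacy.

Specifically, any learner for $Q$ that uses $m$ samples can be turned, in time polynomial in $|X|$, into a private mechanism for databases of size
$$n = m^{3/2}\cdot \poly\log |X| .$$
Conversely, any private mechanism for databases of size $n$ can be turned into a refutation algorithm for $Q$ that uses only $O(n\log (n|X|))$ samples, and hence into a learner. (Here the accuracy and privacy parameters are suppressed.)

We also show that the converse is tight up to polylogarithmic factors whenever the best refutation algorithm is a convex relaxation. As an application, we locate the computational threshold for privately releasing the cuts of a $k$-uniform hypergraph on $d$ vertices, for every even $k \geq 4$. Without a time limit $\tilde O(d)$ edges suffice. In polynomial time $\tilde O(d^{k/2})$ edges suffice and, under the random $k$-XOR hypothesis, $d^{k/2-o(1)}$ are necessary.
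\end{abstract}

\tableofcontents

\section{Introduction}

A curator who holds sensitive records would like to publish their statistics without exposing any one of them. The standard formal requirement is \emph{$(\eps,\delta)$-differential privacy} \cite{DMNS06,DKMMN06}, called \emph{pure} when $\delta=0$ and \emph{approximate} otherwise. Its cost is measured by \emph{sample complexity}, the number of records $n$ at which privacy and accuracy become compatible.

For one-way marginals, Steinke and Ullman \cite{SU15} determined this number up to constant factors for a wide range of $\delta$, and simple, fast mechanisms attain it. For a general family $Q$ of counting queries on a universe $X$, the sample complexity is remarkably small. A polynomial in $\log|X|$ and $\log|Q|$ suffices \cite{BLR08,HR10,Fit26}, and nearly matching lower bounds are known \cite{BUV14,LT25}. Moreover, the answers can be given as \emph{synthetic data}: a distribution on $X$ that agrees with the database on every query. However, the general mechanisms, including the most recent ones \cite{Zou26}, must enumerate both $X$ and $Q$.

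The dependence on $|X|$ cannot be removed for synthetic data, even for two-way marginals \cite{DNRRV09,UV11}. The dependence on $|Q|$ is less well understood. It is the bottleneck whenever $X$ has moderate size and $Q$ is exponentially large, as when the records are edges and the queries are cuts. Some such families admit efficient mechanisms \cite{GRU12,EKKL20}, while certain families built from cryptographic primitives do not \cite{DNRRV09,KMUZ16}. In this work we determine which families fall on which side.

Specifically, we compare private synthetic data with two tasks that involve no privacy. An \emph{agnostic learner} receives labeled examples and must predict almost as well as the best function in $Q$. A \emph{certifier}, or strong refutation algorithm, receives two samples and must output an upper bound on
$$\qn{Z-Z'} := \max_{q \in Q} |q(Z)-q(Z')|,$$
where $q(Z)$ is the average of $q$ over $Z$. The bound has to be small when the two samples come from the same distribution. Both tasks have long been studied, and they are polynomially equivalent \cite{Vad17,KL18}.

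The closest earlier result is due to Gupta, Hardt, Roth, and Ullman \cite{GHRU11}. They showed that query release and agnostic learning have polynomially related complexity \emph{in the statistical query model}. Their release algorithm, like that of \cite{GRU12}, needs a learner that is already private or uses only statistical queries, and their converse does not apply to general mechanisms. Work on \emph{oracle-efficient} privacy tries to start from a non-private optimizer instead. So far it has needed special structure in $Q$ \cite{NRW19}, public data \cite{BBDSW24}, or time to enumerate $Q$ \cite{GAHRW14,VTBSW20}. Our main result needs none of these.

\begin{thm}[Main Theorem]\label{thm:main}
For every family $Q$ of counting queries on $X$ and every $\alpha \leq 1/2$, there are black-box reductions, running in time polynomial in $|X|$, $1/\alpha$, and the sample sizes, with the following guarantees.
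\begin{enumerate}
\item An agnostic learner with $m$ samples and error $\alpha$ yields an $(\eps,\delta)$-differentially private, $O(\alpha)$-accurate synthetic data mechanism, for all $\eps\leq 1$, $0\leq \delta\leq 1/2$, and
$$n \geq O\left(\min\left\{ \frac{m^{3/2}\log^{3/2}|X|\sqrt{\log(1/\delta)}}{\alpha^{5/2}\eps},\ \frac{m^2\log^2|X|}{\alpha^4\eps}\right\}\right).$$
\item An $(\eps,\delta)$-differentially private, $\alpha$-accurate synthetic data mechanism for $n$ records, with $\delta\leq\alpha/n$, yields a certifier with error $O(\alpha)$ and
$$m = O\left(\frac{e^{\eps}\, n\log(n|X|)}{\alpha^2}\right)$$
samples. It also yields an agnostic learner with error $O(\alpha)$ and $O(m^3/\alpha^2)$ samples.
\end{enumerate}
\end{thm}

The learner in the first part may be improper, and privacy holds even if it fails to learn. Composing the two parts shows that efficient approximately private synthetic data implies efficient purely private synthetic data, with a polynomial loss in $n$. The same mechanism also makes any agnostic learner private at a cost of $\poly(|X|)$ in time (Corollary~\ref{cor:learn}). For exponentially large domains, Bun and Zhandry \cite{BZ16} showed under cryptographic assumptions that efficient PAC learners cannot always be made private.

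We point out two limits of the theorem. It says nothing about time $\poly(\log|X|)$, where algorithms must exploit further structure (see e.g.~\cite{GGKKKM26}). Also, its second part is about synthetic data. For mechanisms with arbitrary output we prove only a weaker converse (Remark~\ref{rem:szk}). The restriction on $\delta$ is natural: publishing a random record is unbiased for every $Q$ and is $(0,1/n)$-differentially private.

\subsection{Polynomial Versus Near-Linear Overhead}

Going from a mechanism to a certifier costs only a logarithmic factor in samples. In the other direction, our reduction from an arbitrary learner costs a polynomial. We can remove that loss for certifiers that work by computing a norm, as linear and semidefinite relaxations do. We call these \emph{convex certifiers} (Definition~\ref{def:convex}).

\begin{thm}\label{thm:convex-intro}
If $Q$ has a convex certifier of complexity $m_0$, then for all $\eps\le 1$ and $0<\alpha,\delta\leq 1/2$ there is an efficient $(\eps,\delta)$-differentially private, $O(\alpha)$-accurate synthetic data mechanism for
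$$n \geq m_0\cdot\poly\left(\log|X|,1/\alpha\right)\cdot\frac{\log(1/\delta)}{\eps}.$$
\end{thm}

An oracle that optimizes linear functions over $Q$ gives a convex certifier with $m_0=O(\VC(Q))$. Since $\Omega(\VC(Q))$ records are needed even without a time limit \cite{BLR08}, such an oracle is enough to reach the optimal sample complexity of every family, up to polylogarithmic factors at constant accuracy.

When the best certifier is convex, our two directions meet. This happens for cuts in hypergraphs, where each record is an edge on $k$ of the $d$ vertices and each query asks what fraction of edges cross a given bipartition. For graphs, polynomial-time mechanisms need only $\tilde O(d)$ edges \cite{EKKL20}, and recent work has sharpened the error bounds considerably \cite{EKK26,LM26}. For hypergraphs, $\tilde O(d)$ edges still suffice in exponential time \cite{BLR08}, but computation changes the answer.

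\begin{thm}\label{thm:hyper}
Fix an even $k\geq4$, and let $Q$ be the cut queries on $k$-uniform hypergraphs with $d$ vertices.
\begin{enumerate}
\item For every constant $\alpha>0$, there is a polynomial-time $(\eps,\delta)$-differentially private, $\alpha$-accurate synthetic data mechanism for $n \geq \tilde O(d^{k/2})\cdot \log(1/\delta)/\eps$.
\item Under the random $k$-XOR hypothesis, for every $\gamma>0$, no polynomial-time synthetic data mechanism with $n\leq d^{k/2-\gamma}$ is both $(O(1),o(1/n))$-differentially private and $2^{-k-7}$-accurate.
\end{enumerate}
\end{thm}

The upper bound can also be derived by flattening the hypergraph and applying \cite{EKKL20}. The new part is that it cannot be improved. To our knowledge, this is the first tight gap between efficient and inefficient private synthetic data for a natural family on a polynomial-size universe.

\begin{figure}[h]
\begin{center}
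\begin{tabular}{|l|l||c|c|}
\hline
Given & Obtained & Previous work & This work\\
\hline\hline
learner, $m$ samples & $(\eps,\delta)$ mechanism & private or SQ learners & $n=\tilde O(m^{3/2})$\\
\hline
learner, $m$ samples & $(\eps,0)$ mechanism & private or SQ learners & $n=\tilde O(m^{2})$\\
\hline
optimizer for $Q$ & $(\eps,\delta)$ mechanism & special families & $n=\tilde O(\VC(Q))$\\
\hline\hline
mechanism, $n$ records & certifier & SQ mechanisms & $m=\tilde O(n)$\\
\hline
$k$-XOR hypothesis & lower bound for cuts & $n=\Omega(d)$ & $n\geq d^{k/2-o(1)}$\\
\hline
\end{tabular}
\caption{Our reductions at constant accuracy. SQ stands for statistical query, and $\tilde O$ hides $1/\eps$ and logarithmic factors, including powers of $\log|X|$ and $\log (1/\delta)$.}
\end{center}
\end{figure}

\subsection{Techniques}

\paragraph{Lower Bounds:} Run a mechanism on a random subsample of $Z$, and let $W_Z$ be the law of one synthetic record. Accuracy says that $W_Z$ and $Z$ agree on $Q$. So the total variation distance between $W_Z$ and $W_{Z'}$ is, up to $2\alpha$, an upper bound on $\qn{Z-Z'}$, and we can estimate it in time $\poly(|X|)$. This is our certifier. The work lies in showing that the bound is small when $Z$ and $Z'$ come from the same distribution.

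Private algorithms are known to become stable in this sense after a \emph{quadratic} increase in sample size \cite{BGH23}. We show that a factor of about $\log|X|$ suffices. One synthetic record carries at most $\log|X|$ nats of information about the input. Privacy keeps the posterior of each input record within a constant factor of its prior. For such posteriors, hiding a record among $r-1$ decoys divides the information by about $r$. The argument adapts the tensorization of strong data processing inequalities \cite{Rag16} and the contraction of bounded likelihood ratios \cite{DJW13}. A truncation step, in the spirit of \cite{RRST16}, handles $\delta$.

\paragraph{Upper Bounds:} Private multiplicative weights \cite{HR10,HLM12} repeatedly \emph{publishes} a query that separates its current distribution from the data. This is where $Q$ gets enumerated, and a non-private learner cannot take over the job, because its hypothesis may encode its training set. Our mechanism never publishes a hypothesis. It averages the hypotheses of many copies of the learner, trained on disjoint blocks, and keeps both the average and the weights secret. What it publishes are \emph{samples} from the weights. Each sample is a run of the exponential mechanism \cite{MT07}, and the next learners see the weights only through these public samples, so the sensitivity does not compound.

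The ingredients have precedents. Averaging over blocks is the subsample-and-aggregate method \cite{NRS07}, as used for private prediction \cite{PAEGT17,DF18} and, without accuracy guarantees, for generating data \cite{JYS19}. Sampling from secret weights is used in boosting for queries \cite{DRV10}, where the weights are on $Q$.

For convex certifiers we need a different mechanism, since publishing $m$ samples as above takes about $\sqrt m$ blocks. Each block now solves an entropy-regularized convex program. Its solution barely moves in Hellinger distance when one record changes. We aggregate the solutions in a way that turns this into a bound on the \emph{variance} of the privacy loss, and then polylogarithmically many blocks are enough.

\section{Preliminaries}

Let $X$ be a finite set with $|X|\geq2$. A \emph{database} is a tuple $D\in X^n$, which we identify with its empirical distribution. Two databases are \emph{adjacent} if they differ in one record. For a function $h$ and a distribution $P$ we write $h(P)=\E_{x\sim P}[h(x)]$. The family $Q$ consists of functions $X\to\{0,1\}$, and we take it to be closed under complement, so that $\qn{P-P'}=\max_{q \in Q} (q(P)-q(P'))$.

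\begin{definition}[Differential Privacy \cite{DMNS06,DKMMN06}]
A randomized mechanism $M$ is \emph{$(\eps,\delta)$-differentially private} if $\PP[M(D)\in E]\leq e^\eps\, \PP[M(D')\in E]+\delta$ for all adjacent $D,D'$ and all events $E$.
\end{definition}

\begin{definition}[Synthetic Data]
A \emph{synthetic data mechanism} outputs a distribution on $X$, for instance a list of records. It is \emph{$\alpha$-accurate} if $\E\qn{M(D)-D}\leq\alpha$ for every $D\in X^n$.
\end{definition}

For a distribution $P$ on $X\times\{0,1\}$ and $g:X\to[0,1]$, let $\err_P(g)=\E|g(x)-b|$ and $\opt(P)=\min_{q\in Q}\err_P(q)$.

\begin{definition}[Learners and Certifiers]
An \emph{$(m,\alpha)$-learner} takes $m$ samples from any distribution $P$ on $X\times\{0,1\}$ and outputs $g:X\to[0,1]$ with $\E[\err_P(g)]\leq\opt(P)+\alpha$.

An \emph{$(m,\alpha)$-certifier} is a randomized algorithm $C:X^m\times X^m\to[0,1]$ with two properties.
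\begin{itemize}
\item[] \textbf{Soundness:} For all $Z,Z'\in X^m$, we have $\E [C(Z,Z')]\geq\qn{Z-Z'}-\alpha$.
\item[] \textbf{Completeness:} For every $P$ and independent $Z,Z'\sim P^m$, we have $\E [C(Z,Z')]\leq\alpha$.
\end{itemize}
\end{definition}

\emph{Efficient} means running in expected time polynomial in $|X|$, the sample sizes, and $1/\alpha$. As is customary, we allow arithmetic and random sampling with real numbers. We write $\TV$, $\KL$, and $\chi^2$ for the usual divergences, and $H(P,P')^2=\sum_x(\sqrt{P(x)}-\sqrt{P'(x)})^2$. We use the standard inequalities $\TV\leq\sqrt{\KL/2}$, $\TV\leq H\leq\sqrt{\KL}$, and $\KL\leq\chi^2$.

\begin{fact}[Composition \cite{DRV10}]\label{fact:comp}
The adaptive composition of $k$ mechanisms that are $(\eps_0,0)$-differentially private is $(k\eps_0,0)$-differentially private. If $\eps\leq1$, $\delta\leq1/2$, and $\eps_0\leq\eps/\sqrt{8k\ln(1/\delta)}$, then it is also $(\eps,\delta)$-differentially private.
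\end{fact}

\begin{fact}[Multiplicative Weights \cite{CL06}]\label{fact:mw}
Let $f_1,\dots,f_T:X\to[0,1]$ be arbitrary, let $\eta>0$, and let $P_t(x)\propto\exp(\eta\sum_{u<t}f_u(x))$. For every distribution $D$,
$$\frac1T\sum_{t=1}^T \big(f_t(D)-f_t(P_t)\big)\leq\frac{\ln|X|}{\eta T}+\frac\eta8.$$
\end{fact}

Both of our mechanisms split the database into random disjoint blocks. The next fact lets us treat a block as an i.i.d.\ sample.

\begin{fact}[Resampling]\label{fact:block}
Let $B$ be a uniformly random sequence of $m$ distinct indices in $[n]$. One can efficiently generate a uniformly distributed $I\in[n]^m$ whose entries all come from $B$. Moreover, given the set of entries of $B$, each entry of $I$ is uniform on that set.
\end{fact}

To see this, draw a uniform element of $[n]^m$ and replace its $j$-th distinct value, in order of first appearance, by $B_j$.

\section{Lower Bounds for Efficient Mechanisms}

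The following is the first claim in the second part of Theorem~\ref{thm:main}. The passage from a certifier to a learner is in Appendix~\ref{app:learn}.

\begin{thm}\label{thm:lower}
Let $M$ be an $(\eps,\delta)$-differentially private, $\alpha$-accurate synthetic data mechanism for $n$ records, with $\delta\leq\alpha/n$. For every integer $r\geq(e^\eps+1)\ln((n+1)|X|)/\alpha^2$, there is an efficient $(nr,5\alpha)$-certifier that uses $M$ as a black box.
\end{thm}

We view a sample $Z\in X^{nr}$ as $n$ rows of $r$ records. For a mechanism $A$ on $X^n$, let $W_Z$ be the law of its output when its input consists of one uniformly random record from each row. The main tool is that $W_Z$ hardly depends on $Z$.

\begin{lem}[Stability]\label{lem:stable}
Let $A:X^n\to Y$ be $(\eps,\delta)$-differentially private, with $Y$ finite. Let $P$ be a distribution on $X$, and let $W$ be the law of $A(x)$ for $x\sim P^n$. Put $B=e^\eps+1$ and $\ell=\min\{\ln((n+1)|Y|),\ n\ln B\}$. Then
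$$\underset{Z\sim P^{nr}}{\E}\big[\TV(W_Z,W)\big]\leq n\delta+\sqrt{B\ell/r}.$$
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:lower} from Lemma~\ref{lem:stable}]
Let $A$ run $M$ and output one record drawn from the result. Then $A$ is $(\eps,\delta)$-differentially private with range $X$, and $|\E[q(A(D))]-q(D)|\leq\alpha$ for all $q$ and $D$. If $D$ has one random record from each row of $Z$, then $\E [q(D)]=q(Z)$. Thus $\qn{W_Z-Z}\leq\alpha$ for every $Z$, and so
\begin{equation}\label{eq:sound}
\qn{Z-Z'}\leq\TV(W_Z,W_{Z'})+2\alpha\qquad\text{for all } Z,Z'.
\end{equation}
The certifier draws $K=\lceil|X|/\alpha^2\rceil$ samples from each of $W_Z$ and $W_{Z'}$, and outputs the total variation distance between the two empirical distributions.

By convexity, its expected output is at least $\TV(W_Z,W_{Z'})$. With \eqref{eq:sound}, this gives soundness. Each empirical distribution is within expected distance $\frac12\sqrt{|X|/K}\leq\alpha/2$ of its source. So for $Z,Z'\sim P^{nr}$, the expected output is at most $\alpha+2\,\E[\TV(W_Z,W)]$, which is at most $5\alpha$ by Lemma~\ref{lem:stable}.
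\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
We may assume that $P$ and $W$ have full support. Let $K$ be the channel that maps a record to a row of length $r$, by putting the record in a uniformly random position and filling the other positions independently from $P$. We can generate $Z$ and an output $y\sim W_Z$ in a different order: draw $x\sim P^n$, let $y=A(x)$, and let row $Z_i$ be the result of applying $K$ to $x_i$. Let $\mu_y$ be the law of $x$ given $y$, and write $\mu K$ for the law of $Z$ when $x\sim\mu$. Then
\begin{equation}\label{eq:swap}
\E_Z\big[\TV(W_Z,W)\big]=\E_{y\sim W}\big[\TV(\mu_yK,P^{nr})\big],
\end{equation}
since both sides equal the distance between the law of $(Z,y)$ and the product of its marginals.

\medskip\noindent\emph{Contraction.} Let $\nu$ be a distribution on $X$ with density $u\leq B$ relative to $P$. Applying $K$ gives a row with density $\frac1r\sum_{j}u(z_j)$ relative to $P^r$. Also $u\ln u-u+1\geq(u-1)^2/2B$ on $[0,B]$, because the left side has second derivative at least $1/B$. Therefore
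\begin{equation}\label{eq:one}
\KL(\nu K\|P^r)\leq\chi^2(\nu K\|P^r)=\frac{\E_P[(u-1)^2]}{r}\leq\frac{2B}{r}\,\KL(\nu\|P).
\end{equation}
Call a distribution $\mu$ on $X^n$ \emph{bounded} if $\mu(x_i\mid x_{<i})\leq B\cdot P(x_i)$ for all $i$ and $x$. Suppose that $x\sim\mu$ for a bounded $\mu$, and let $\nu_i$ be the law of $x_i$ given $Z_{<i}$. Given $x_{<i}$, the record $x_i$ is independent of $Z_{<i}$. Hence $\nu_i$ is the average of $\mu(\cdot\mid x_{<i})$ given $Z_{<i}$, and it has density at most $B$. The chain rule, \eqref{eq:one}, and convexity give
\begin{equation}\label{eq:tensor}
\KL(\mu K\|P^{nr})=\sum_i\E\big[\KL(\nu_iK\|P^r)\big]\leq\frac{2B}r\sum_i\E\big[\KL(\mu(\cdot\mid x_{<i})\|P)\big]=\frac{2B}r\,\KL(\mu\|P^n).
\end{equation}

\medskip\noindent\emph{Truncation.} When $\delta>0$ the posterior $\mu_y$ need not be bounded, so we modify it. Draw $x_1,x_2,\dots$ in order from $\mu_y$, and accept $x_i$ with probability $\min\{1,e^\eps P(x_i)/\mu_y(x_i\mid x_{<i})\}$. At the first rejection, discard $x_i$ and draw $x_i,\dots,x_n$ independently from $P$. Let $\tilde\mu_y$ be the law of the result. Given the past, the next record has law at most $e^\eps P+P$ if there has been no rejection, and law $P$ otherwise. So $\tilde\mu_y$ is bounded.

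The probability that the first rejection occurs at step $i$ is at most
$$\sum_{x_{\leq i}}\big(\mu_y(x_{\leq i})-e^\eps\mu_y(x_{<i})P(x_i)\big)_+ .$$
By Bayes' rule, the average of this quantity over $y\sim W$ is
$$\underset{x_{\leq i}\sim P^i}{\E}\Big[\sum_y\big(\PP[A(x)=y\mid x_{\leq i}]-e^\eps\,\PP[A(x)=y\mid x_{<i}]\big)_+\Big]\leq\delta.$$
The inequality holds because the two conditional laws are mixtures of output distributions on adjacent databases. Summing over $i$ gives
\begin{equation}\label{eq:trunc}
\E_{y \sim W}\big[\TV(\mu_y,\tilde\mu_y)\big]\leq n\delta.
\end{equation}

\medskip\noindent\emph{Information.} Splitting according to the time of the first rejection,
$$\tilde\mu_y(x)\leq\mu_y(x)+\sum_{i=1}^n\mu_y(x_{<i})\prod_{j\geq i}P(x_j)\leq\frac{n+1}{W(y)}\,P^n(x).$$
The last step uses $\mu_y(E)\leq P^n(E)/W(y)$ for every event $E$. Hence $\KL(\tilde\mu_y\|P^n)\leq\ln((n+1)/W(y))$, whose average over $y \sim W$ is at most $\ln((n+1)|Y|)$. Boundedness also gives $\KL(\tilde\mu_y\|P^n)\leq n\ln B$. So by \eqref{eq:tensor}, Pinsker's inequality, and concavity,
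$$\E_{y\sim W}\big[\TV(\tilde\mu_yK,P^{nr})\big]\leq\sqrt{B\ell/r}.$$
Combining this with \eqref{eq:swap} and \eqref{eq:trunc} completes the proof.
\end{proof}

\begin{rem}[Arbitrary Outputs]\label{rem:szk}
Suppose that $A$ outputs any summary from which each query can be estimated in $[0,1]$ with expected error $\alpha$, even by an inefficient procedure. Then \eqref{eq:sound} still holds. For $\eps=O(1)$ and $\delta\leq\alpha/n$, Lemma~\ref{lem:stable} makes the expected value of its right side $O(\alpha)$ once $r\geq O(n/\alpha^2)$, whatever the sizes of $X$ and $Y$. So certification with $O(n^2/\alpha^2)$ samples reduces to estimating the distance between two efficiently samplable distributions. That is the Statistical Difference problem of \cite{SV03}, whose standard gap version lies in $\mathsf{AM}\cap\mathsf{coAM}$. Synthetic data is needed only to estimate this distance efficiently.
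\end{rem}

\section{New Mechanisms for Synthetic Data}

\subsection{Arbitrary Learners}

We prove something more general than the first part of Theorem~\ref{thm:main}. A \emph{discriminator} with $m$ samples is any randomized algorithm that receives $m$ i.i.d.\ samples from each of two distributions $P$ and $P'$, and outputs a function $h:X\to[0,1]$. Its \emph{advantage} is
$$\adv(P,P')=\E[h(P)-h(P')].$$
Every discriminator can be fooled privately.

\begin{thm}\label{thm:fool}
For every discriminator with $m$ samples and all $\theta\leq1/2$, $\eps\leq1$, and $0\leq\delta\leq1/2$, the mechanism in Figure~\ref{fig:mech} has the following properties.
\begin{itemize}
\item \textbf{Privacy:} It is $(\eps,\delta)$-differentially private if
$$n \geq O\left(\min\left\{ \frac{m^{3/2}\log^{3/2}|X|\sqrt{\log(1/\delta)}}{\theta^{5/2}\eps},\ \frac{m^2\log^2|X|}{\theta^4\eps}\right\}\right).$$
\item \textbf{Accuracy:} For every $D$, its output satisfies $\frac1T\sum_{t=1}^T\E[\adv(D,R_t)]\leq\theta$.
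\item \textbf{Efficiency:} It runs the discriminator $LT$ times and otherwise takes time $\poly(n,|X|,1/\theta)$.
\end{itemize}
\end{thm}

\begin{figure}[ht]
\begin{framed}
\noindent Input: $D\in X^n$.

\noindent Let $T=\lceil 2\ln|X|/\theta^2\rceil$, \quad $s=\lceil4m/\theta\rceil$, \quad $L=\lfloor n/m\rfloor$.

\noindent For $t=1,\dots,T$:
\begin{enumerate}
\item Let $P_t(x)\propto\exp\big(\theta\sum_{u<t}f_u(x)\big)$.
\item Draw $s$ independent records from $P_t$ and publish them as $R_t$.
\item Choose $L$ disjoint blocks of $m$ indices in $[n]$, uniformly at random.
\item For each block $l$, run the discriminator to obtain $h_{t,l}$. Its first sample is drawn from $D$ using block $l$, as in Fact~\ref{fact:block}. Its second sample consists of $m$ records drawn from $R_t$ with replacement.
\item Let $f_t=\frac1L\sum_l h_{t,l}$.
\end{enumerate}
\noindent Output $R_1,\dots,R_T$.
\end{framed}
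\vspace{-4mm}
\caption{The mechanism for an arbitrary discriminator.}\label{fig:mech}
\end{figure}

\begin{proof}
We begin with privacy. Fix all the randomness used in steps 3 and 4. It is independent of the data, so it suffices to prove privacy for each fixing. Now $f_u$ is a deterministic function of $D$ and $R_u$. Consider two adjacent databases and a common transcript of published records. In each round at most one block contains the differing record, so the two versions of $f_u$ differ by at most $1/L$ at every point. The two versions of $P_t$ are therefore within a factor $e^{\eps_0}$ at every point, where $\eps_0=2\theta T/L$.

The output is thus an adaptive composition of $sT$ draws, each $(\eps_0,0)$-differentially private. By Fact~\ref{fact:comp}, it suffices that
$$L\geq\frac{2\theta T}{\eps}\cdot\min\left\{\sqrt{8sT\ln(1/\delta)},\ sT\right\}.$$
Multiplying by $m$ and substituting for $s$ and $T$ gives the stated bound.

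We turn to accuracy. Condition on everything before round $t$, so that $P_t$ is fixed, and consider one hypothesis $h=h_{t,l}$. Given $R_t$, its inputs are i.i.d.\ samples from $D$ and from $R_t$. Hence
$$\E[h(D)-h(R_t)]=\E[\adv(D,R_t)].$$
The hypothesis depends on at most $m$ of the $s$ records in $R_t$. Given those records, their positions, and $h$, the other records are still i.i.d.\ from $P_t$. So $\E [h(R_t)]\geq\E [h(P_t)]-m/s$. Averaging over $l$,
$$\E[f_t(D)-f_t(P_t)]\geq\E[\adv(D,R_t)]-m/s.$$
By Fact~\ref{fact:mw} with $\eta=\theta$, the average of the left side over $t$ is at most $\theta/2+\theta/8$. Since $m/s\leq\theta/4$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
An $(m,\alpha)$-learner gives a discriminator as follows. Form each example by tossing a fair coin and taking either a record from $P$ with label $1$ or a record from $P'$ with label $0$. On this distribution, any $g$ has error $\frac12-\frac12(g(P)-g(P'))$. So the learner's hypothesis achieves
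$$\adv(P,P')\geq\qn{P-P'}-2\alpha.$$
Apply Theorem~\ref{thm:fool} with $\theta=\alpha$, and output the concatenation $R$ of $R_1,\dots,R_T$. By convexity,
$$\E\qn{R-D}\leq\frac1T\sum_t\E\qn{R_t-D}\leq3\alpha. \qedhere$$
\end{proof}

A different discriminator makes the learner itself private.

\begin{cor}\label{cor:learn}
Given an $(m,\alpha)$-learner, and with $n$ as in part 1 of Theorem~\ref{thm:main}, there is an efficient $(\eps,\delta)$-differentially private algorithm that takes $D\in(X\times\{0,1\})^n$ and outputs a hypothesis $g$ of that learner with $\E[\err_D(g)]\leq\opt(D)+5\alpha$.
\end{cor}

\begin{proof}
We use the universe $X\times\{0,1\}$. Given samples from $P$ and $P'$, train $g_1$ on the even mixture of $P$ with the label-flipped version of $P'$, and train $g_2$ on $P'$. Comparing $g_1$ with the best function in $Q$ for $P$ gives
$$\E[\err_{P'}(g_1)-\err_P(g_1)]\geq\opt(P')-\opt(P)-2\alpha.$$
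Also $\E[\err_{P'}(g_2)]\leq\opt(P')+\alpha$. Let the discriminator output $h(x,b)=\frac12(1-|g_1(x)-b|+|g_2(x)-b|)$. Adding the two inequalities,
$$2\,\adv(P,P')\geq\E[\err_P(g_2)]-\opt(P)-3\alpha.$$
Apply Theorem~\ref{thm:fool} with $\theta=\alpha$, pick $t$ uniformly, and train $g$ on $m$ samples from $R_t$. This is postprocessing, and the last display with $P=D$ and $P'=R_t$ gives the bound.
\end{proof}

\subsection{Convex Certifiers}

\begin{definition}[Convex Certifier]\label{def:convex}
A \emph{convex certifier of complexity $m_0\geq1$} is an efficiently computable seminorm $\Phi$ on $\mathbb{R}^X$ such that, for all distributions $P,P'$ and all $m$,
$$\qn{P-P'}\leq\Phi(P-P')\leq\|P-P'\|_1\qquad\text{and}\qquad\underset{Z\sim P^m}{\E}[\Phi(Z-P)]\leq\sqrt{m_0/m}.$$
\end{definition}

For such a seminorm, $\min\{1,\Phi(Z-Z')\}$ is an $(\lceil 4m_0/\alpha^2\rceil,\alpha)$-certifier. The seminorm $\max_{q \in Q}|\langle q,\cdot\rangle|$ has complexity $O(\VC(Q))$, by uniform convergence. Since $\E\|Z-P\|_1\leq\sqrt{|X|/m}$, we may always assume that $m_0\leq|X|$.

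Set
$$\lambda=\frac{\ln|X|}\alpha,\quad\kappa=\frac4\alpha\ln\frac{|X|}\alpha,\quad t=\frac{2\ln(1/\delta)}\eps,\quad m=\left\lceil\frac{256\,m_0\kappa^4\lambda^2}{\alpha^4}\right\rceil,\quad s=\left\lceil\frac{12m_0}{\alpha^2}\right\rceil.$$
Let $U$ be the uniform distribution on $X$. For a distribution $S$, define the convex function
$$F_S(P)=\Phi(S-P)+\KL(P\|U)/\lambda$$
on distributions. Let $P_S$ minimize it up to additive error $1/m$, as computed by the ellipsoid method.

\begin{lem}\label{lem:proj}
For all $S$ and $S'$, we have $\qn{S-P_S}\leq2\alpha$ and
$$H(P_S,P_{S'})\leq\sqrt{2\lambda\,\Phi(S-S')}+2\sqrt{\lambda/m}.$$
\end{lem}

\begin{proof}
First, $\Phi(S-P_S)\leq F_S(P_S)\leq F_S(S)+1/m\leq\alpha+1/m \le 2\alpha$.

Next, let $P_S^*$ be the exact minimizer. Since $\Phi$ is convex and $\KL$ is the Bregman divergence of $\KL(\cdot\|U)$, first-order optimality gives
$$F_S(P)\geq F_S(P_S^*)+\KL(P\|P_S^*)/\lambda\qquad\text{for all }P.$$
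Taking $P=P_S$ shows that $H(P_S,P_S^*)\leq\sqrt{\lambda/m}$. Now take $P=P_{S'}^*$. Since $|F_S-F_{S'}|\leq\Phi(S-S')$ everywhere, we get $\KL(P_{S'}^*\|P_S^*)\leq2\lambda\Phi(S-S')$. The triangle inequality for $H$ finishes the proof.
\end{proof}

The mechanism is shown in Figure~\ref{fig:convex}. Its density $p$ is taken with respect to counting measure on $X$ times Lebesgue measure on $(0,1]$, together with an atom of mass one at a dummy outcome $\bot$. Informally, $p$ picks a point under the graphs of nearly all the $P_l$. Rejection sampling draws from $p$ in $O(|X|)$ expected trials.

\begin{figure}[ht]
\begin{framed}
\noindent Input: $D\in X^n$, where $L=\lfloor n/m\rfloor\geq\kappa t$.
\begin{enumerate}
\item Choose $L$ disjoint random blocks $S_1,\dots,S_L$ of $m$ records, and compute $P_l=P_{S_l}$.
\item Let $\varphi(\bot)=0$, and for $y\in X$ and $u\in(0,1]$ let
$$\varphi(y,u)=\frac1L\sum_{l=1}^L\Big(1-\sqrt{P_l(y)/u}\Big)_+.$$
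\item Draw $s$ independent samples from the density $p\propto e^{-\kappa\varphi}$.
\item Output the $y$-coordinates of the samples other than $\bot$ (or $U$, if there are none).
\end{enumerate}
\end{framed}
\vspace{-4mm}
\caption{The mechanism for a convex certifier.}\label{fig:convex}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:convex-intro}]
The condition $L\geq\kappa t$ holds once $n\geq O(m_0\log^7(|X|/\alpha)\log(1/\delta)/\alpha^{11}\eps)$, which has the required form.

\medskip\noindent\emph{Privacy.} Fix the blocks. Replacing one record changes at most one $S_l$, by at most $2/m$ in $\Phi$. Write $P_l'$, $\varphi'$, and $p'$ for the new objects, and let $a_y=(\sqrt{P_l(y)}-\sqrt{P_l'(y)})^2$. By Lemma~\ref{lem:proj},
$$\sum_ya_y\leq\frac{16\lambda}m\leq\zeta:=\frac{\alpha^4}{16\,m_0\kappa^4\lambda}.$$
Let $\xi=\kappa(\varphi'-\varphi)$. Then $\xi(\bot)=0$, and since $\kappa/L\leq1/t$,
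$$|\xi(y,u)|\leq\frac1t\min\Big\{1,\sqrt{a_y/u}\Big\}.$$
The atom at $\bot$ makes the normalizing constant of $p$ at least one, so $p\leq1$. The function $a\ln(e/a)$ is concave and increasing on $[0,1]$. Therefore
$$v:=\E_p[\xi^2]\leq\frac1{t^2}\sum_y\int_0^1\min\{1,a_y/u\}\,du=\frac1{t^2}\sum_ya_y\ln\frac e{a_y}\leq\frac\zeta{t^2}\ln\frac{e|X|}\zeta.$$
We have $m_0\leq|X|$, $\kappa\geq11$, and $8\ln|X|,\ \lambda,\ 1/\alpha\leq\kappa$. These give $\ln(e|X|/\zeta)\leq3\kappa$. Also $s\zeta\leq\kappa^{-4}$. Hence $sv\leq1/(3t^2)$.

The privacy loss of one draw is $\ln(p/p')=\xi+\ln\E_p[e^{-\xi}]$. Since $t\geq1$, $|t\xi|\leq1$, and $e^z\leq1+z+z^2$ for $|z|\leq1$,
$$\E_p[e^{t\xi}]\leq\exp(t\,\E_p[\xi]+t^2v)\qquad\text{and}\qquad\E_p[e^{-\xi}]\leq\exp(-\E_p[\xi]+v).$$
So $\E_p[(p/p')^t]\leq e^{2t^2v}$. By Markov's inequality, the total loss of the $s$ draws exceeds $\eps$ with probability at most
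$$\exp(2st^2v-t\eps)\leq e^{2/3}\delta^2\leq\delta.$$
This implies $(\eps,\delta)$-differential privacy.

\medskip\noindent\emph{Accuracy.} Let $w(y)=\int_0^1e^{-\kappa\varphi(y,u)}\,du$. The records in the output are i.i.d.\ from the distribution $W\propto w$. We compare $w$ with $P_D$.

For a lower bound, integrate $e^{-\kappa\varphi}\geq1-\kappa\varphi$ over $u\leq P_D(y)$. The $l$-th term of $\varphi$ is at most one and vanishes for $u\leq P_l(y)$. Thus
$$\sum_y\big(P_D(y)-w(y)\big)_+\leq\beta:=\frac\kappa L\sum_l\TV(P_l,P_D).$$
By Fact~\ref{fact:block} and Jensen's inequality, $\E[\Phi(S_l-D)]\leq\sqrt{m_0/m}$. So Lemma~\ref{lem:proj} gives
$$\E[\beta]\leq4\kappa\sqrt\lambda\,(m_0/m)^{1/4}\leq\alpha.$$

For an upper bound, let $\bar P$ be the average of the $P_l$. By concavity, $\varphi(y,u)\geq1-\sqrt{\bar P(y)/u}$, which is at least $\alpha/4$ when $u\geq(1+\alpha)\bar P(y)$. Hence $w(y)\leq(1+\alpha)\bar P(y)+\alpha/|X|$, and $\sum_yw(y)\leq1+2\alpha$.

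Together, these bounds give $\sum_y\min\{W(y),P_D(y)\}\geq(1-\beta)/(1+2\alpha)$. So $\TV(W,P_D)\leq\beta+2\alpha$, and Lemma~\ref{lem:proj} gives $\E\qn{W-D}\leq5\alpha$.

Finally we account for sampling. Except with probability $2\alpha$ we have $\beta\leq1/2$, and then each draw differs from $\bot$ with probability at least $1/3$. In that case Chebyshev's inequality shows that the output has at least $s/6$ records, except with probability $12/s\leq\alpha$. By Definition~\ref{def:convex}, these records are within expected distance $\sqrt{6m_0/s}\leq\alpha$ of $W$. The mechanism is therefore $9\alpha$-accurate.
\end{proof}

We made no effort to minimize the powers of $\log|X|$ and $1/\alpha$.

\section{Cuts in Hypergraphs}

Fix an even $k\geq4$ and let $X=[d]^k$. For $S\subseteq[d]$, let $u_S(e)=1$ if the vertices of $e$ lie all inside $S$ or all outside $S$, and let $u_S(e)=0$ otherwise. The family $Q$ consists of the cut queries $1-u_S$ and their complements.

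A \emph{$k$-XOR instance} on $v$ variables is a list of $N$ pairs $(e_i,b_i)\in[v]^k\times\{\pm1\}$. For $s\in\{\pm1\}^v$, write $\chi_s(e)=\prod_js(e_j)$. The \emph{value} of the instance is $\max_s\frac1N\sum_ib_i\chi_s(e_i)$.

\begin{hyp}[Random $k$-XOR]
Let $\gamma>0$ and $N=\lceil v^{k/2-\gamma}\rceil$. No randomized polynomial-time algorithm, for all large $v$, both accepts a uniformly random instance with probability $2/3$ and rejects every instance of value at least $1/2$ with probability $2/3$.
\end{hyp}

This is the standard extension of Feige's hypothesis \cite{Fei02}. The best known algorithms need about $v^{k/2}$ constraints \cite{AOW15,BM16}, and the sum-of-squares hierarchy provably does no better \cite{KMOW17}.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
For the upper bound, view $z\in\mathbb{R}^X$ as a matrix whose rows and columns are indexed by $[d]^{k/2}$. Let
$$\Phi(z)=\max\sum_{a,b}z_{a,b}\langle f_a,g_b\rangle,$$
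where the maximum is over vectors $f_a,g_b$ of length at most one. This is a semidefinite program, and $\Phi(z)\leq\|z\|_1$. Given $S$, let $f_a=g_a$ be $(1,0)$ if $a$ lies inside $S$, $(0,1)$ if $a$ lies outside $S$, and zero otherwise. Then $\langle f_a,g_b\rangle=u_S(a,b)$, so $\qn{P-P'}\leq\Phi(P-P')$.

By Grothendieck's inequality, $\Phi$ is at most twice the maximum over $f_a,g_b\in\{\pm1\}$. There are $2^{2d^{k/2}}$ such choices, so Hoeffding's inequality gives $\E[\Phi(Z-P)]\leq\sqrt{12\,d^{k/2}/m}$. Thus $\Phi$ is a convex certifier of complexity $12\,d^{k/2}$, and Theorem~\ref{thm:convex-intro} applies.

For the lower bound, suppose that a mechanism as in the statement exists. Take an instance with $v$ variables and $N=\lceil v^{k/2-\gamma/2}\rceil$ constraints. Let $d=kv$, identify $[d]$ with $[k]\times[v]$, and identify $e\in[v]^k$ with the edge $((1,e_1),\dots,(k,e_k))$.

For $\sigma\in\{\pm1\}^k$, let $S(\sigma)=\{(j,i):\sigma_js(i)=1\}$. Exactly two vectors $\sigma$ leave $e$ uncut, namely $\pm(s(e_1),\dots,s(e_k))$. Since $k$ is even, both have product $\chi_s(e)$. So $2\chi_s(e)=\sum_\sigma(\prod_j\sigma_j)\,u_{S(\sigma)}(e)$, and for any two lists of such edges,
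\begin{equation}\label{eq:polar}
\chi_s(Z)-\chi_s(Z')\leq2^{k-1}\qn{Z-Z'}.
\end{equation}

Let $r=\lfloor0.45N/n\rfloor=\Omega(d^{\gamma/2})$ and $m=nr$. For large $v$ we have $0.4N\leq m\leq0.45N$, and Theorem~\ref{thm:lower} gives a polynomial-time $(m,\alpha')$-certifier $C$ with $\alpha'=5\cdot2^{-k-7}\leq2^{-k}/25$.

Our algorithm rejects if either sign appears fewer than $m$ times. Otherwise it lets $Z$ be the first $m$ edges with $b_i=1$ and $Z'$ the first $m$ edges with $b_i=-1$. By repetition it estimates the mean $\bar c$ of $C(Z,Z')$ to within $\alpha'$, with probability $0.99$. It accepts if the estimate is at most $11\alpha'$.

Suppose that the instance has value at least $1/2$. At most $0.2N$ constraints are unused, so some $s$ has $\chi_s(Z)-\chi_s(Z')\geq0.3N/m\geq2/3$. By \eqref{eq:polar}, $\qn{Z-Z'}\geq2^{-k}$. Soundness gives $\bar c\geq24\alpha'$, so the algorithm rejects with probability $0.99$.

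Suppose instead that the instance is random. Both signs appear at least $m$ times with probability $1-o(1)$. Given the signs, $Z$ and $Z'$ are independent samples from one distribution. By completeness and Markov's inequality, $\bar c\leq10\alpha'$ with probability $0.9$. So the algorithm accepts with probability at least $0.89-o(1)$, contradicting the hypothesis.
\end{proof}

\appendix

\section{From Certifiers to Learners}\label{app:learn}

Kothari and Livni \cite{KL18}, following Vadhan \cite{Vad17}, showed that refutation implies agnostic learning, using a hybrid argument and agnostic boosting \cite{KK09}. We give their argument in our notation. Together with Theorem~\ref{thm:lower}, it completes the proof of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:learn}
An $(m,\alpha)$-certifier can be efficiently turned into an $(O(m^3/\alpha^2),6\alpha)$-learner.
\end{thm}

The proof uses the certifier to build a weak discriminator.

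\begin{lem}\label{lem:hybrid}
An $(m,\alpha)$-certifier $C$ yields an efficient discriminator with $2m$ samples such that $\adv(P,P')\geq(\qn{P-P'}-2\alpha)/m$ for all $P,P'$.
\end{lem}

\begin{proof}
Draw $z\sim P^m$, $z',Z''\sim P'^m$, and a uniform $i\in[m]$. Output
$$h(x)=C\big((z_1,\dots,z_{i-1},x,z'_{i+1},\dots,z'_m),\ Z''\big).$$
The sum over $i$ telescopes, so $m\cdot\adv(P,P')=\E[C(z,Z'')]-\E[C(z',Z'')]$. The first term is at least $\qn{P-P'}-\alpha$, by soundness and convexity. The second is at most $\alpha$, by completeness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Let $p(x)=\E[b\mid x]$, and take inner products with respect to the marginal distribution of $x$. Let $q$ be an optimal function in $Q$. Fix any $x_0\in X$, and suppose for now that we know the bit $c=q(x_0)$. Put $T=\lceil(4m/\alpha)^2\rceil$ and $g_1=0$.

In round $t$, let $\sigma_t(x)=1$ if $g_t(x)\geq1/2$ and $\sigma_t(x)=0$ otherwise. To sample from $P_+$, draw an example $(x,b)$ and output $x$ if $b=1$ and $x_0$ otherwise. Define $P_-$ in the same way, with $b$ replaced by a fresh bit of mean $g_t(x)$. For every function $h$,
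$$h(P_+)-h(P_-)=\langle p-g_t,\ h-h(x_0)\rangle.$$
Run the discriminator of Lemma~\ref{lem:hybrid} on $P_+$ and $P_-$ to get $h_t$. Let
$$u_t=\frac12\Big(h_t-h_t(x_0)+\frac{c-\sigma_t}m\Big),$$
so that $|u_t|\leq1$. Let $g_{t+1}$ be $g_t+u_t/\sqrt T$, clipped to $[0,1]$.

Clipping does not increase the distance to $p$, so
$$\|p-g_{t+1}\|^2\leq\|p-g_t\|^2-\frac2{\sqrt T}\langle p-g_t,u_t\rangle+\frac1T.$$
Summing over $t$ gives $\frac1T\sum_t\langle p-g_t,u_t\rangle\leq1/\sqrt T$. On the other hand, Lemma~\ref{lem:hybrid} shows that, given the past,
$$2m\,\E\langle p-g_t,u_t\rangle\geq\langle p-g_t,q-c\rangle-2\alpha+\langle p-g_t,c-\sigma_t\rangle=\langle p-g_t,q-\sigma_t\rangle-2\alpha.$$
Since $(1-2g_t)(\sigma_t-q)\leq0$ pointwise,
$$\err(\sigma_t)-\err(q)=\langle1-2p,\sigma_t-q\rangle\leq2\langle p-g_t,q-\sigma_t\rangle.$$
Hence the average of $\sigma_1,\dots,\sigma_T$ has expected error at most $\err(q)+4\alpha+4m/\sqrt T\leq\err(q)+5\alpha$.

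We run this procedure for both values of $c$, and keep the better hypothesis as measured on $O(1/\alpha^2)$ fresh examples. This adds at most $\alpha$ to the expected error. The total number of examples is $O(mT)=O(m^3/\alpha^2)$.
\end{proof}

\end{document}
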